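\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\S}{{\mathbb S}}
\def\Re{{\rm Re}}
\def\ii{{\rm i}}
\def\cqfd{\hfill$\Box$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\title{Alexandrov-embedded $n$-noids are ground states of the Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\em Abstract: we prove that a constant mean curvature $n$-noid is Alexandrov-embedded if and only if its induced metric satisfies one explicit integral inequality. This rests on a Weierstrass representation of all mean-convex Alexandrov-embedded spheres: up to similarity, they correspond bijectively to the Riemannian metrics on the sphere, up to scale.}

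\section{Introduction}
The method of Dorfmeister, Pedit and Wu \cite{dpw} produces surfaces of constant mean curvature (CMC) from holomorphic data. It has been used to construct CMC $n$-noids, which are genus zero surfaces with $n$ Delaunay ends: for $n=3$ in \cite{dw,skkr}, and for all $n$, with small necks, by Traizet \cite{traizet1,traizet2}.

The global theory of these surfaces \cite{kks} concerns the Alexandrov-embedded ones, which bound an immersed solid. Gro\ss e-Brauckmann, Kusner and Sullivan have classified them when the ends are coplanar \cite{gks1,gks2}. They point out in \cite{gks2} that the DPW method could in principle reach whole moduli spaces, with no symmetry, but that embeddedness is hard to detect with it. In \cite{traizet2}, as in the earlier construction of Mazzeo and Pacard \cite{mp}, Alexandrov-embeddedness is inherited from a nearby minimal $n$-noid and nearby Delaunay surfaces. Such an argument needs small necks.

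\medskip
One would like a test which applies to every $n$-noid and involves only what the representation computes. Our first theorem provides it. The mean curvature $H$ is the average of the principal curvatures, and CMC means $H=1$. Precise definitions are in Section \ref{section-AE}.

\begin{theorem}\label{thm-noid}
Let $f:\C\cup\{\infty\}\setminus\{p_1,\cdots,p_n\}\to\R^3$ be a CMC $n$-noid, with induced metric $e^{2u}|dz|^2$. The following are equivalent:
\begin{enumerate}
\item $f$ is Alexandrov-embedded.
\item For every smooth complex function $a$ with compact support in $\C\setminus\{p_1,\cdots,p_n\}$,
\begin{equation}\label{eq-criterion}
\int_\C e^{u}|a|^2\,dx\,dy\leq 4\int_\C e^{-u}\left|\frac{\partial a}{\partial\overline z}\right|^2dx\,dy.
\end{equation}
\item The Dirac operator of the induced metric has no spectrum in $(-1,1)$.
\end{enumerate}
\end{theorem}

No assumption is made on the necksizes, the symmetries, the non-degeneracy or the type of the ends. In the DPW method, with the notations of \cite{traizet2}, one has $e^u|dz|=2B_{11}(z,0)^2|\beta(z,0)|$. So the test involves only one entry of the potential and one entry of the positive Iwasawa factor, both at $\lambda=0$.

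\medskip
Theorem \ref{thm-noid} comes from a result about compact surfaces whose mean curvature is positive but not constant. If $g$ is the induced metric of such a surface, the metric $H^2g$ is invariant under similarities of $\R^3$. For a metric $\gamma$ on $\S^2$, let $\mu_1(\gamma)$ be the smallest positive eigenvalue of its Dirac operator. We call the corresponding eigenspinors ground states.

\begin{theorem}\label{thm-sphere}
Let $\gamma$ be any smooth Riemannian metric on $\S^2$.
\begin{enumerate}
\item There exists a mean-convex Alexandrov-embedded immersion $f:\S^2\to\R^3$ such that $H^2g$ is a constant multiple of $\gamma$. It is unique up to similarity, and the constant is $\mu_1(\gamma)^2$.
\item It is obtained by inserting a ground state of $\gamma$ in the Weierstrass formula \eqref{eq-weierstrass}, and it bounds an immersed ball.
\item A mean-convex immersion of $\S^2$ is Alexandrov-embedded if and only if $\mu_1(H^2g)=1$.
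\end{enumerate}
\end{theorem}

This may be compared with the Weyl problem, in which convex surfaces correspond to metrics of positive curvature. Here the metric is arbitrary, and the surface is found by solving a linear equation. There are two immediate consequences.

\begin{corollary}\label{cor-contractible}
The space of mean-convex Alexandrov-embedded immersions of $\S^2$ modulo similarities, with the $C^\infty$ topology, is homeomorphic to the space of metrics on $\S^2$ with $\mu_1=1$. In particular it is contractible.
\end{corollary}

\begin{corollary}\label{cor-fillin}
For every metric $\gamma$ on $\S^2$, $\mu_1(\gamma)$ is the largest $c$ for which there is a compact orientable $3$-manifold of nonnegative scalar curvature, with mean-convex boundary $\S^2$ satisfying $H^2g=c^2\gamma$. The maximum is attained by a flat ball.
\end{corollary}

One direction of these results is known. Hijazi, Montiel and Zhang \cite{hmz} and Hijazi and Montiel \cite{hm} proved that the boundary of a compact mean-convex flat solid satisfies the spectral bound (Theorem \ref{thm-HM} below). The uniqueness in Theorem \ref{thm-sphere} and the implication $(1)\Rightarrow(2)$ in Theorem \ref{thm-noid} rely on their inequality. What is new, to our knowledge, is the converse: in genus zero, the spectral bound produces the solid. The key step is that a ground state on the sphere never vanishes (Theorem \ref{thm-zeros}).

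The spinor form of the Weierstrass representation is classical \cite{ks,friedrich,taimanov}, and the role of $H^2g$ in it is stressed in \cite{kpp}. Ammann \cite{ammann} used first eigenspinors of extremal metrics to construct branched CMC immersions. Buzano, Haslhofer and Hershkovits \cite{bhh} proved by mean curvature flow that the space of embedded mean-convex spheres is path-connected. Corollary \ref{cor-contractible} determines the whole homotopy type in the Alexandrov-embedded class, but does not imply their theorem.

Theorem \ref{thm-noid} does not classify the non-coplanar $n$-noids. In particular we do not decide whether their moduli space is smooth or connected.

\section{Alexandrov-embedded surfaces}\label{section-AE}
An immersion is {\em mean-convex} if its mean curvature vector never vanishes. We then write this vector as $HN$, with $H>0$ and $|N|=1$.

\begin{definition}\label{def-noid}
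A CMC $n$-noid is a conformal immersion $f$ of $\Sigma=\S^2\setminus\{p_1,\cdots,p_n\}$ with $H=1$ and the following property. At each $p_j$, there is a local complex coordinate $w=e^{-(t+\ii\theta)}$ and a Delaunay surface (unduloid, cylinder or nodoid), conformally parametrized by $f_j(t,\theta)$ with $\theta$ the rotation angle, such that $f-f_j$ and all its derivatives in $(t,\theta)$ tend to $0$ as $t\to\infty$.
\end{definition}

This is the behavior of the ends produced by the DPW method \cite{krs}, and of the ends of all Alexandrov-embedded CMC surfaces of finite topology \cite{kks}.

\begin{definition}\label{def-AE}
A mean-convex immersion $f$ of $\S^2$ is Alexandrov-embedded if it extends to an immersion $F:W\to\R^3$ of a compact $3$-manifold with boundary $\S^2$, with $N$ pointing into $W$.

A CMC $n$-noid $f$ is Alexandrov-embedded if its ends are embedded and it extends to a proper immersion $F$ of $W=\overline W\setminus\{p_1,\cdots,p_n\}$, where $\overline W$ is a compact $3$-manifold with boundary $\S^2$, with $N$ pointing into $W$.
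\end{definition}

We always give $W$ the flat metric induced by $F$. The next lemma is a form of Blaschke's rolling theorem (see \cite{howard}).

\begin{lemma}\label{lemma-collar}
Let $f:\S^2\to\R^3$ be mean-convex and Alexandrov-embedded, with principal curvatures $|\kappa_i|\leq\kappa$. Then $E(p,s)=\exp_p(sN(p))$ embeds $\S^2\times[0,1/\kappa)$ in $W$.
\end{lemma}

Proof: wherever $E$ is defined and $s<1/\kappa$, it is a local diffeomorphism, because $F\circ E=f+sN$. Let $s_0>0$ be the supremum of the $s<1/\kappa$ such that $E$ is defined and injective on $\S^2\times[0,s]$. Assume $s_0<1/\kappa$.

For $s<s_0$, the point $E(p,s)$ is at distance $s$ from $\partial W$. By continuity this also holds for $s=s_0$, so $E$ is defined slightly beyond $s_0$. By maximality, $E$ is not injective on $\S^2\times[0,s_0]$. Hence $E(p,s_0)=E(q,s_0)$ for some $p\neq q$.

Through this point pass two sheets of the parallel surface $E(\cdot,s_0)$, and their one-sided neighborhoods $\{s<s_0\}$ are disjoint. So the sheets are tangent, with opposite normals. Over the tangent plane they are graphs $u_1\leq u_2$, with $N$ pointing up on the first and down on the second. Their mean curvature with respect to $N$ is
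$$\frac12\sum_{i=1}^2\frac{\kappa_i}{1-s_0\kappa_i}\geq H>0.$$
Thus $\Delta u_1>0>\Delta u_2$ at the contact point. This is impossible at a minimum of $u_2-u_1$.\cqfd

\begin{proposition}\label{prop-deform}
Let $(f_t)_{0\leq t\leq1}$ be a path of mean-convex immersions of $\S^2$, continuous in the $C^\infty$ topology. If $f_0$ is Alexandrov-embedded and bounds an immersed ball, the same is true of $f_1$.
\end{proposition}

Proof: let $\kappa$ bound the principal curvatures of all the $f_t$, and let $\delta=1/(2\kappa)$. By compactness, there is $\varepsilon>0$ such that whenever $|t'-t|<\varepsilon$, $f_{t'}$ is a reparametrization of a normal graph $f_t+vN_t$, with $|v|<\delta$ and $N_{t'}$ close to $N_t$.

Suppose $f_t$ bounds an immersed ball $W$. Attach an outer collar $\S^2\times(-\delta,0]$ to $W$, and extend $F$ to it by $f_t+sN_t$. By Lemma \ref{lemma-collar}, the enlarged manifold contains an embedded copy of $\S^2\times(-\delta,\delta)$. The graph of $v$ in this product bounds a ball, on which $F$ extends $f_{t'}$. We reach $t=1$ in finitely many steps.\cqfd

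\section{Background}
\subsection{The Dirac operator}
Consider a Riemann surface with a spin structure and a conformal metric $e^{2u}|dz|^2$. A spinor $\chi$ is given in the coordinate $z$ by a pair of complex functions $(a,b)$, such that $a\sqrt{dz}$ and $\overline b\sqrt{dz}$ do not depend on the coordinate. This identifies the spinors of conformal metrics. The norm and the Dirac operator are
\begin{equation}\label{eq-dirac}
|\chi|^2=e^{-u}(|a|^2+|b|^2),\qquad
D\chi=2e^{-u}\left(\frac{\partial b}{\partial z},-\frac{\partial a}{\partial\overline z}\right).
\end{equation}
We denote by $\langle\,,\rangle$ the real part of the hermitian product. Integrals are taken with respect to the area element unless another measure is written. We use the following standard facts.
\begin{itemize}
\item $D$ is elliptic and symmetric. It is essentially self-adjoint if the metric is complete.
\item For a real function $k$, $D(k\chi)=kD\chi+\nabla k\cdot\chi$. The dot is Clifford multiplication, which satisfies $|X\cdot\chi|=|X||\chi|$ and $\langle X\cdot\chi,\chi\rangle=0$.
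\item (Lichnerowicz) $D^2=\nabla^*\nabla+K/2$, where $K$ is the Gauss curvature.
\item Multiplication by $\ii$ and the map $(a,b)\mapsto(-\overline b,\overline a)$ commute with $D$. They generate an action of the quaternions, written $\chi\mapsto\chi c$, for which each fiber is a quaternionic line.
\item The map $(a,b)\mapsto(a,-b)$ anticommutes with $D$, so the spectrum is symmetric.
\end{itemize}
The sphere has a unique spin structure, and $D$ has no kernel there because there are no holomorphic $1$-forms. So for any metric on $\S^2$,
\begin{equation}\label{eq-rayleigh}
\int|D\chi|^2\geq\mu_1^2\int|\chi|^2\qquad\mbox{for all $\chi\in H^1$.}
\end{equation}

\subsection{The Weierstrass representation}\label{section-weierstrass}
Let $\psi=(a,b)$ be a nowhere vanishing solution of $D\psi=\mu\psi$ for a metric $\gamma$, with $\mu>0$. Then the $1$-form in
\begin{equation}\label{eq-weierstrass}
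f=\Re\int\left(a^2-\overline b^2,\;\ii(a^2+\overline b^2),\;2a\overline b\right)dz
\end{equation}
has closed real part. On a simply connected surface, $f$ is a mean-convex conformal immersion, with
\begin{equation}\label{eq-gH}
g=|\psi|^4\gamma,\qquad H=\mu|\psi|^{-2},\qquad H^2g=\mu^2\gamma.
\end{equation}
Multiplying $\psi$ by a non-zero quaternion changes $f$ by a similarity.

Conversely, a mean-convex immersion $f$ of an oriented surface induces a spin structure. After replacing $f$ by $-f$ if necessary, it is given by \eqref{eq-weierstrass}, where $D\psi=\psi$ for the metric $H^2g$. If $H=1$, then $|\psi|=1$. See \cite{ks,friedrich,taimanov}.

For an $n$-noid, the induced spin structure is the restriction of that of $\S^2$. Indeed, each end contains an essential annulus on which $f$ is regularly homotopic to an equatorial annulus of the round sphere.

\subsection{Two results on mean-convex solids}
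In both statements, $W$ is a compact Riemannian $3$-manifold whose boundary has mean curvature $H>0$ with respect to the inner normal, and induced metric $g$.

\begin{theorem}[Hijazi, Montiel \cite{hm}]\label{thm-HM}
If $W$ is spin and has nonnegative scalar curvature, then the Dirac operator of $(\partial W,H^2g)$, with the induced spin structure, has no eigenvalue in $(-1,1)$.
\end{theorem}

\begin{theorem}[Meeks, Yau \cite{my}]\label{thm-MY}
A smooth simple closed curve in $\partial W$ which is contractible in $W$ bounds a properly embedded minimal disk in $W$.
\end{theorem}

\section{Ground states on the sphere}
\subsection{Multiplication by a meromorphic function}
For a complex function $h$ and a spinor $\chi=(a,b)$, we define
$$h\star\chi=(ha,\overline h\,b),\qquad\mbox{so that}\quad|h\star\chi|=|h||\chi|.$$
Assume $h$ is holomorphic and let $X=2\nabla(\Re\,h)$. Then
\begin{equation}\label{eq-star}
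D(h\star\chi)=\overline h\star D\chi,\qquad
D(\overline h\star\chi)=h\star D\chi+X\cdot\chi.
\end{equation}
The first identity is immediate from \eqref{eq-dirac}. The second follows from the first, because $h\star\chi+\overline h\star\chi=2(\Re\,h)\chi$. In particular,
\begin{equation}\label{eq-defect}
D\psi=\mu\psi\quad\Longrightarrow\quad(D^2-\mu^2)(h\star\psi)=\mu\,X\cdot\psi.
\end{equation}

Now fix a metric on $\S^2$, let $\mu=\mu_1$ and define
$$Q(\chi,\varphi)=\int\left(\langle D\chi,D\varphi\rangle-\mu^2\langle\chi,\varphi\rangle\right),\qquad Q(\chi)=Q(\chi,\chi).$$
By \eqref{eq-rayleigh}, $Q\geq0$, so $Q$ satisfies the Cauchy--Schwarz inequality.

Let $h$ be meromorphic, and let $\zeta$ be a real Lipschitz function vanishing near the poles of $h$. By \eqref{eq-star}, for any spinor $\chi$,
\begin{equation}\label{eq-Qweight}
Q(\zeta h\star\chi)=\int|h|^2\left(|D(\zeta\chi)|^2-\mu^2\zeta^2|\chi|^2\right).
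\end{equation}
If $\psi$ is a ground state, then $D(\zeta\psi)=\mu\zeta\psi+\nabla\zeta\cdot\psi$, and these two terms are orthogonal. Hence
\begin{equation}\label{eq-Qground}
Q(\zeta h\star\psi)=\int|h|^2|\nabla\zeta|^2|\psi|^2.
\end{equation}

\subsection{Ground states have no zeros}
\begin{theorem}\label{thm-zeros}
For every metric on $\S^2$, a non-zero ground state vanishes nowhere. The ground states form a quaternionic line.
\end{theorem}

Proof: suppose a ground state $\psi$ vanishes at $z_0$. Since the genus is zero, there is a meromorphic function $h$ of degree one with its pole at $z_0$. The product $|h||\psi|$ is bounded, and $X$ has no zero on $\S^2\setminus\{z_0\}$.

Choose logarithmic cut-off functions $\zeta_k$, vanishing near $z_0$ and equal to $1$ outside disks shrinking to $z_0$, with $\int|\nabla\zeta_k|^2\to0$. By \eqref{eq-Qground}, $Q(\zeta_kh\star\psi)\to0$. Let $\varphi$ be a smooth spinor supported away from $z_0$. For large $k$, Equation \eqref{eq-defect} gives
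$$\left|\mu\int\langle X\cdot\psi,\varphi\rangle\right|=|Q(\zeta_kh\star\psi,\varphi)|\leq Q(\zeta_kh\star\psi)^{1/2}\,Q(\varphi)^{1/2}.$$
Letting $k\to\infty$, we obtain $X\cdot\psi=0$, so $\psi=0$.

It follows that evaluation at a point is an injective quaternion-linear map from the space of ground states to a quaternionic line.\cqfd

\section{Mean-convex spheres}
We now prove Theorem \ref{thm-sphere}. By Theorem \ref{thm-zeros} and Section \ref{section-weierstrass}, each metric $\gamma$ on $\S^2$ determines, up to similarity, a mean-convex immersion $f_\gamma$ with $H^2g=\mu_1(\gamma)^2\gamma$.

\begin{proposition}\label{prop-continuous}
The immersion $f_\gamma$ can be chosen to depend continuously on $\gamma$, in the $C^\infty$ topology.
\end{proposition}

Proof: let $\gamma_0$ be the round metric and $D_0$ its Dirac operator. First let $\gamma=e^{2v}\gamma_0$. By \eqref{eq-dirac}, the eigenvalue equation is $D_0\psi=\mu e^v\psi$. So $1/\mu_1(\gamma)$ is the largest eigenvalue of the compact self-adjoint operator $e^{v/2}D_0^{-1}e^{v/2}$, with eigenvector $e^{v/2}\psi$.

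This operator acts on a fixed Hilbert space and depends continuously on $v$. Its largest eigenvalue has constant multiplicity by Theorem \ref{thm-zeros}, so the eigenspace varies continuously. By elliptic regularity it does so in $C^\infty$. We normalize $\psi$ by prescribing its value at a base point, and integrate \eqref{eq-weierstrass} from that point.

In general, write $\gamma=\Phi^*(e^{2v}\gamma_0)$, where $\Phi$ is an orientation preserving diffeomorphism fixing three given points. The pair $(\Phi,v)$ depends continuously on $\gamma$ (see \cite{ee}). We take $f_\gamma=f_{e^{2v}\gamma_0}\circ\Phi$.\cqfd

\medskip
{\em Uniqueness.} Let $f$ be a mean-convex Alexandrov-embedded immersion with $H^2g=c^2\gamma$, $c>0$. Up to replacing $f$ by $-f$, it is represented by an eigenspinor of $\gamma$ with eigenvalue $c$. So $c\geq\mu_1(\gamma)$. Theorem \ref{thm-HM} gives $\mu_1(c^2\gamma)\geq1$, that is, $c\leq\mu_1(\gamma)$. Hence this eigenspinor is a ground state, and $f$ is similar to $f_\gamma$.

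\medskip
{\em Existence.} By the previous paragraph, $f_{\gamma_0}$ is a round sphere. The immersions $f_{(1-t)\gamma_0+t\gamma}$ form a continuous path of mean-convex immersions. By Proposition \ref{prop-deform}, $f_\gamma$ is Alexandrov-embedded and bounds an immersed ball. This proves Points 1 and 2.

\medskip
For Point 3, let $f$ be mean-convex and $\gamma=H^2g$. If $f$ is Alexandrov-embedded, then $\mu_1(\gamma)=1$ by Point 1. Conversely, if $\mu_1(\gamma)=1$, then the spinor representing $\pm f$ is a ground state, so $f$ is similar to $f_\gamma$.\cqfd

\medskip
Proof of the corollaries: the map $f\mapsto H^2g$ is continuous. By Theorem \ref{thm-sphere}, it induces a bijection from the space in Corollary \ref{cor-contractible} to $\{\gamma:\mu_1(\gamma)=1\}$. The inverse is continuous by Proposition \ref{prop-continuous}. The continuous map $\gamma\mapsto\mu_1(\gamma)^2\gamma$ retracts the convex set of all metrics onto $\{\mu_1=1\}$, which is therefore contractible.

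In Corollary \ref{cor-fillin}, the inequality $c\leq\mu_1(\gamma)$ is Theorem \ref{thm-HM}, since orientable $3$-manifolds are spin. Equality is attained by the ball which $f_\gamma$ bounds.\cqfd

\section{CMC $n$-noids}
In this section we prove Theorem \ref{thm-noid}. Let $g$ be the induced metric of $f$. Replacing $f$ by $-f$ if necessary, $f$ is represented by a spinor $\psi$ on $\Sigma$ with
$$D\psi=\psi,\qquad|\psi|=1.$$
By \eqref{eq-dirac}, Inequality \eqref{eq-criterion} applied to $a$ and to $\overline b$ is the same as
\begin{equation}\label{eq-gap}
\int_\Sigma|D\chi|^2\geq\int_\Sigma|\chi|^2\qquad\mbox{for all $\chi$ with compact support in $\Sigma$.}
\end{equation}
(The point $\infty$ plays no role, because points have zero $H^1$ capacity.) Since $g$ is complete, Conditions (2) and (3) are both equivalent to \eqref{eq-gap}.

\subsection{Example}
Consider the CMC cylinder covered $m$ times, for which $e^u=m/(2|z|)$ on $\C^*$. Write $z=e^{s+\ii\theta}$ and $a=e^{-s/2}v$. Then \eqref{eq-criterion} becomes
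$$\frac{m^2}{4}\int|v|^2\,ds\,d\theta\leq\int\left|v_s-\tfrac12v+\ii v_\theta\right|^2ds\,d\theta.$$
By Fourier analysis, this means that $m^2/4\leq\xi^2+(k+\frac12)^2$ for all real $\xi$ and all integers $k$. It holds only for the embedded cylinder, $m=1$.

\subsection{The inequality is necessary}
Assume $f$ is Alexandrov-embedded, and let $\chi$ have compact support. Choose a closed ball in $\R^3$ whose interior contains the image of the support, and whose boundary sphere is transverse to $f$. Its preimage in $W$ is compact, because $F$ is proper. It is bounded by two mean-convex faces which meet at an interior angle less than $\pi$.

By Lemma \ref{lemma-corner} in the appendix, we can round the edge and obtain a smooth compact flat solid with mean-convex boundary. This boundary coincides with $\Sigma$ near the support of $\chi$, where $H^2g=g$. Theorem \ref{thm-HM} gives \eqref{eq-gap}.

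\medskip
From now on we assume \eqref{eq-gap}. The plan is to close the ends conformally, so that Theorem \ref{thm-sphere} applies, and then to show that the resulting spheres converge to $f$. The second step needs care: $\psi$ is not square integrable, so it does not belong to an isolated eigenvalue.

\subsection{Closing the ends}
On each end, $g=e^{2v}(dt^2+d\theta^2)$, where $v$ and its derivatives are bounded. Let $v_0$ be a lower bound for $v$ on all the ends. Fix a smooth function $\sigma:\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $R$, we define a metric $g_R$ by replacing $v$, on each end, with
$$(1-\sigma(t-R))\,v+\sigma(t-R)\,(v_0+R-t).$$
For $t\geq R+1$, we have $g_R=e^{2(v_0+R)}|dw|^2$. So $g_R$ is a smooth metric on $\S^2$. It is conformal to $g$, it satisfies $g_R\leq g$, and it equals $g$ except where $t>R$. Its curvature is bounded independently of $R$.

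Fix $z_0\in\Sigma$, two small concentric closed disks $B\subset{\rm int}\,B'\subset\Sigma$ centered at $z_0$, and a meromorphic function $h$ of degree one with its pole at $z_0$. Let $X=2\nabla(\Re\,h)$ and $m=|X|$, both computed with $g_R$. In what follows, $C$ denotes constants independent of $R$. We have
\begin{equation}\label{eq-X}
|\nabla m|\leq|\nabla X|\leq Cm\qquad\mbox{on $\S^2\setminus B$.}
\end{equation}
Indeed, $dh/dw$ is holomorphic and non-zero at $p_j$. So on the part $t\leq R+1$ of an end, $m$ is comparable to $e^{-t}$ and $|\nabla X|=O(e^{-t})$. On the flat cap $t\geq R+1$, $m$ is comparable to $e^{-R}$ and $|\nabla X|=O(e^{-2R})$.

Let $\mu_R=\mu_1(g_R)$, and let $Q_R$ be the form $Q$ of the metric $g_R$. Let $\psi_R$ be a ground state of $g_R$, normalized by
$$\max_{B'}|\psi_R|=1.$$
Decreasing $u$ decreases the left side of \eqref{eq-criterion} and increases its right side. Moreover, spinors supported away from finitely many points are dense in $H^1(\S^2)$. So our hypothesis gives
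\begin{equation}\label{eq-mu1}
\mu_R\geq1.
\end{equation}

Let $\eta_R$ be the function equal to $0$ where $t\geq R$, affine in $t$ for $R/2\leq t\leq R$, and equal to $1$ elsewhere. Then $\int|\nabla\eta_R|^2\leq C/R$ and $\int\eta_R^2\geq R/C$. Since $g_R=g$ on the support of $\eta_R$,
$$0\leq Q_R(\eta_R\psi)=\int|\nabla\eta_R|^2-(\mu_R^2-1)\int\eta_R^2.$$
Together with \eqref{eq-mu1}, this gives
\begin{equation}\label{eq-null}
Q_R(\eta_R\psi)\leq\frac CR,\qquad 0\leq(\mu_R-1)\int\eta_R^2\leq\frac CR,\qquad\mu_R\to1.
\end{equation}

\subsection{Convergence of the ground states}
\begin{proposition}\label{prop-bound}
$\displaystyle\int_{\S^2\setminus B'}m^2|\psi_R|^2\leq C$.
\end{proposition}

Proof: fix smooth functions $\zeta,\vartheta$ with values in $[0,1]$, as follows. The function $\zeta$ vanishes near $z_0$ and equals $1$ outside $B$. The function $\vartheta$ vanishes near $B$ and equals $1$ outside $B'$. Let
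$$\varphi=\vartheta^2X\cdot\psi_R,\qquad I^2=\int\vartheta^2m^2|\psi_R|^2.$$
By \eqref{eq-defect}, \eqref{eq-Qground} and the normalization of $\psi_R$,
$$Q_R(\zeta h\star\psi_R,\varphi)=\mu_RI^2,\qquad Q_R(\zeta h\star\psi_R)\leq C.$$
Hence $I^4\leq C\,Q_R(\varphi)\leq C\int|\nabla\varphi|^2$.

We write $\varphi=(\vartheta X/m)\cdot(\vartheta m\psi_R)$. By \eqref{eq-X},
$$|\nabla\varphi|\leq C\vartheta m|\psi_R|+|\nabla(\vartheta m\psi_R)|.$$
By the Lichnerowicz formula and the curvature bound,
\begin{align*}
\int|\nabla(\vartheta m\psi_R)|^2&\leq\int|D(\vartheta m\psi_R)|^2+CI^2\\
&=\int|\nabla(\vartheta m)|^2|\psi_R|^2+(\mu_R^2+C)I^2\leq C(1+I^2).
\end{align*}
In the last step we used \eqref{eq-X} again, and the fact that $\nabla\vartheta$ is supported in $B'$. So $I^4\leq C(1+I^2)$, and $I$ is bounded.\cqfd

\medskip
By Proposition \ref{prop-bound}, $\psi_R$ is bounded in $L^2$ on each compact subset of $\Sigma$. By elliptic estimates, along a sequence $R\to\infty$, it converges in $C^\infty_{\rm loc}(\Sigma)$ to a solution of $D\psi_\infty=\psi_\infty$ with $\max_{B'}|\psi_\infty|=1$.

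\begin{proposition}\label{prop-limit}
We have $\psi_\infty=\psi c$ for some non-zero quaternion $c$.
\end{proposition}

Proof: define $c$ by $\psi_\infty(z_0)=\psi(z_0)c$. We shall show that $\chi_\infty=\psi_\infty-\psi c$ is zero, by a quantitative version of the proof of Theorem \ref{thm-zeros}. Let
$$\phi_R=\eta_R\psi c,\qquad\chi_R=\psi_R-\phi_R,$$
$$\tau_R=(D-\mu_R)\phi_R=(1-\mu_R)\phi_R+\nabla\eta_R\cdot\psi c.$$
Then $\chi_R\to\chi_\infty$ in $C^\infty_{\rm loc}(\Sigma)$, and $D\chi_R=\mu_R\chi_R-\tau_R$. Pointwise, $\langle\phi_R,\tau_R\rangle=(1-\mu_R)|\phi_R|^2$. So \eqref{eq-null} gives
\begin{equation}\label{eq-small}
Q_R(\phi_R)+\int|\tau_R|^2+\int|\langle\phi_R,\tau_R\rangle|\leq\frac CR.
\end{equation}
Let $\zeta$ be any real Lipschitz function which vanishes near $z_0$ and equals $1$ outside $B$. Set $k=\zeta^2|h|^2$, a bounded Lipschitz function on $\S^2$.

\begin{claim}\label{claim-flux}
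For fixed $\zeta$, $\int k\langle\chi_R,\tau_R\rangle\to0$ as $R\to\infty$.
\end{claim}

Proof: by \eqref{eq-small}, it is enough to treat $\int k\langle\psi_R,\tau_R\rangle$. We have $(D-\mu_R)(k\psi_R)=\nabla k\cdot\psi_R$. Since $D$ is symmetric,
$$\int\langle\phi_R,\nabla k\cdot\psi_R\rangle=\int k\langle\tau_R,\psi_R\rangle.$$
Expanding $Q_R$ and using this identity, we find
$$Q_R(\phi_R,k\psi_R)=2\mu_R\int k\langle\tau_R,\psi_R\rangle+\int\langle\tau_R,\nabla k\cdot\psi_R\rangle.$$
Outside $B$, we have $|\nabla k|\leq|h|m\leq Cm$. By \eqref{eq-Qground} applied with $h=1$, and Proposition \ref{prop-bound},
$$Q_R(k\psi_R)=\int|\nabla k|^2|\psi_R|^2$$
is bounded independently of $R$. By the Cauchy--Schwarz inequality and \eqref{eq-small}, both $Q_R(\phi_R,k\psi_R)$ and $\int\langle\tau_R,\nabla k\cdot\psi_R\rangle$ are $O(R^{-1/2})$. The claim follows.\cqfd

\medskip
We return to the proof of Proposition \ref{prop-limit}. We have
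$$D(\zeta\chi_R)=\mu_R\zeta\chi_R+\nabla\zeta\cdot\chi_R-\zeta\tau_R.$$
So by \eqref{eq-Qweight},
$$Q_R(\zeta h\star\chi_R)=\int|h|^2|\nabla\zeta\cdot\chi_R-\zeta\tau_R|^2-2\mu_R\int k\langle\chi_R,\tau_R\rangle.$$
By \eqref{eq-small} and Claim \ref{claim-flux},
$$\lim_{R\to\infty}Q_R(\zeta h\star\chi_R)=\int|h|^2|\nabla\zeta|^2|\chi_\infty|^2.$$
Let $\varphi$ be smooth with compact support in $\Sigma\setminus\{z_0\}$, and take $\zeta=1$ near this support. By local convergence and \eqref{eq-defect},
$$\lim_{R\to\infty}Q_R(\zeta h\star\chi_R,\varphi)=\int\langle X\cdot\chi_\infty,\varphi\rangle,$$
where $X$ is now computed with $g$. The Cauchy--Schwarz inequality for $Q_R$ therefore yields
$$\left(\int\langle X\cdot\chi_\infty,\varphi\rangle\right)^2\leq\int|h|^2|\nabla\zeta|^2|\chi_\infty|^2\;\int|D\varphi|^2.$$
Since $\chi_\infty(z_0)=0$, the function $|h||\chi_\infty|$ is bounded on $B$. With a logarithmic cut-off, we can make $\int|\nabla\zeta|^2$ as small as we wish. Hence $X\cdot\chi_\infty=0$, so $\chi_\infty=0$. Finally, $c\neq0$ because $\psi_\infty\neq0$.\cqfd

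\medskip
Let $f_R:\S^2\to\R^3$ be given by the Weierstrass formula applied to $\psi_Rc^{-1}$, with $f_R(z_0)=f(z_0)$. By Theorem \ref{thm-sphere}, $f_R$ is mean-convex, Alexandrov-embedded and bounds an immersed ball. By Proposition \ref{prop-limit},
\begin{equation}\label{eq-convergence}
f_R\to f\qquad\mbox{in $C^\infty_{\rm loc}(\Sigma)$.}
\end{equation}

\subsection{Alexandrov-embeddedness}
On the Delaunay surface $f_j$, choose a parallel circle of smallest radius, and let $\Pi_j$ be its plane. Along this circle, the mean curvature vector is parallel to $\Pi_j$. It points toward the axis for an unduloid or a cylinder, and away from the axis for a nodoid. If the circle is far enough along the end, Definition \ref{def-noid} gives the following.
\begin{itemize}
\item Near the circle, $f$ meets $\Pi_j$ transversally along a closed curve $c_j\subset\Sigma$. This curve bounds a disk $D_j\subset\S^2$ around $p_j$, and the $D_j$ are disjoint.
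\item The image $f(c_j)$ is a strictly convex curve, which bounds a flat disk $\Delta_j\subset\Pi_j$.
\item Along $c_j$, the scalar product of $N$ with the inner conormal of $\Delta_j$ is negative if $f_j$ is a nodoid, and positive otherwise.
\item If $f_j$ is not a nodoid, then $f$ embeds $D_j\setminus\{p_j\}$ on one side of $\Pi_j$. Its image, together with $\Delta_j$, bounds a solid tube $V_j\subset\R^3$ diffeomorphic to $\Delta_j\times[0,\infty)$.
\end{itemize}
Let $\Sigma_0$ be the compact surface obtained by removing the interiors of the $D_j$ from $\S^2$.

\begin{claim}\label{claim-ball}
There is an immersed ball $F:W\to\R^3$ with mean-convex boundary, such that $F=f$ on a neighborhood of $\Sigma_0$ in $\partial W=\S^2$.
\end{claim}

Proof: let $\vartheta$ be a cut-off function with compact support in $\Sigma$, equal to $1$ near $\Sigma_0$. For $0\leq s\leq1$, consider $f_R+s\vartheta(f-f_R)$. Outside the support of $\vartheta$, this map is $f_R$. On the support it is $C^2$-close to $f$ for large $R$, by \eqref{eq-convergence}. So these maps form a path of mean-convex immersions, and Proposition \ref{prop-deform} applies.\cqfd

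\begin{claim}\label{claim-disks}
The curves $c_j$ bound disjoint properly embedded disks $\widehat\Delta_j\subset W$, which $F$ maps diffeomorphically onto the $\Delta_j$. None of the $f_j$ is a nodoid.
\end{claim}

Proof: since $W$ is a ball, Theorem \ref{thm-MY} gives a properly embedded minimal disk $\widehat\Delta_j$ bounded by $c_j$. Its image under $F$ is a minimal disk with boundary in $\Pi_j$, so it lies in $\Pi_j$. An immersion of a disk in a plane which embeds the boundary is an embedding. So $F$ is a diffeomorphism from $\widehat\Delta_j$ to $\Delta_j$.

The inner conormal of $\widehat\Delta_j$ cannot point out of $W$, and $N$ is the inner normal of $W$. This excludes nodoids.

The disks are totally geodesic and have disjoint boundaries. If two of them met at an interior point, their intersection would contain a straight segment through that point. This segment continues in both disks until it reaches $\partial W$. Its endpoint would belong to both boundaries, which is impossible.\cqfd

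\medskip
Each disk $\widehat\Delta_j$ separates the ball $W$. Let $W_0$ be the compact piece bounded by $\Sigma_0\cup\widehat\Delta_1\cup\cdots\cup\widehat\Delta_n$. Near $\widehat\Delta_j$, the map $F$ sends $W_0$ to the same side of $\Pi_j$ as the part of $f(\Sigma_0)$ adjacent to $c_j$. This is the side opposite to $V_j$.

We may therefore glue each $V_j$ to $W_0$, identifying $\Delta_j$ with $\widehat\Delta_j$, and extend $F$ by the inclusion of $V_j$. The result is a proper immersion of a $3$-manifold with boundary $\Sigma$. It restricts to $f$ on the boundary, with $N$ pointing inside. Adding one point at infinity to each $V_j$ gives a compact manifold with boundary $\S^2$. Hence $f$ is Alexandrov-embedded, and Theorem \ref{thm-noid} is proved.\cqfd

\appendix
\section{Appendix: rounding a convex edge}
We include a proof of the following standard fact.

\begin{lemma}\label{lemma-corner}
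Let $W$ be a compact Riemannian $3$-manifold bounded by two faces with positive mean curvature for the inner normal. Assume that they meet transversally along closed curves, at an interior angle less than $\pi$. Then $W$ can be modified in an arbitrarily small neighborhood of these curves so that its boundary becomes smooth, with positive mean curvature.
\end{lemma}

Proof: near the edge, write $W=\{\rho_1\leq0,\ \rho_2\leq0\}$, where $\rho_1,\rho_2$ are the signed distance functions to the extended faces. Let $q$ be a smooth even convex function, with $q(x)=|x|$ for $|x|\geq1$ and $q''>0$ on $(-1,1)$. For small $\varepsilon>0$, replace $W$ near the edge by $\{\rho\leq0\}$, where
$$\rho=\frac{\rho_1+\rho_2}{2}+\frac\varepsilon2\,q(x),\qquad x=\frac{\rho_1-\rho_2}{\varepsilon}.$$
This changes the boundary only at distance $O(\varepsilon)$ from the edge. With $\alpha=(1+q'(x))/2$, we have
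$$d\rho=\alpha\,d\rho_1+(1-\alpha)\,d\rho_2,$$
$$\nabla^2\rho=\alpha\nabla^2\rho_1+(1-\alpha)\nabla^2\rho_2+\frac{q''(x)}{2\varepsilon}(d\rho_1-d\rho_2)^2.$$
By transversality, $d\rho\neq0$, and the restriction of $d\rho_1-d\rho_2$ to $\ker d\rho$ has norm bounded below. We must show that the trace of $\nabla^2\rho$ on $\ker d\rho$ is positive.

There is $\delta>0$ such that, if $\alpha\leq\delta$ or $\alpha\geq1-\delta$ and $\varepsilon$ is small, the first two terms together have positive trace. This follows by continuity from the mean-convexity of the faces. The third term is nonnegative. If $\delta\leq\alpha\leq1-\delta$, then $q''(x)$ is bounded below, and the third term dominates for small $\varepsilon$.\cqfd

\begin{thebibliography}{99}
\bibitem{ammann} B. Ammann: The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions. {\em Comm. Anal. Geom.} 17 (2009).
\bibitem{bhh} R. Buzano, R. Haslhofer, O. Hershkovits: The moduli space of two-convex embedded spheres. {\em J. Differential Geom.} 118 (2021).
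\bibitem{dpw} J. Dorfmeister, F. Pedit, H. Wu: Weierstrass type representation of harmonic maps into symmetric spaces. {\em Comm. Anal. Geom.} 6 (1998).
\bibitem{dw} J. Dorfmeister, H. Wu: Construction of constant mean curvature $n$-noids from holomorphic potentials. {\em Math. Z.} 258 (2008).
\bibitem{ee} C. Earle, J. Eells: A fibre bundle description of Teichm\"uller theory. {\em J. Differential Geom.} 3 (1969).
\bibitem{friedrich} T. Friedrich: On the spinor representation of surfaces in Euclidean 3-space. {\em J. Geom. Phys.} 28 (1998).
\bibitem{gks1} K. Gro\ss e-Brauckmann, R. Kusner, J. Sullivan: Triunduloids: embedded constant mean curvature surfaces with three ends and genus zero. {\em J. Reine Angew. Math.} 564 (2003).
\bibitem{gks2} K. Gro\ss e-Brauckmann, R. Kusner, J. Sullivan: Coplanar constant mean curvature surfaces. {\em Comm. Anal. Geom.} 15 (2007).
\bibitem{hm} O. Hijazi, S. Montiel: A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type. {\em Asian J. Math.} 18 (2014).
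\bibitem{hmz} O. Hijazi, S. Montiel, X. Zhang: Dirac operator on embedded hypersurfaces. {\em Math. Res. Lett.} 8 (2001).
\bibitem{howard} R. Howard: Blaschke's rolling theorem for manifolds with boundary. {\em Manuscripta Math.} 99 (1999).
\bibitem{kpp} G. Kamberov, F. Pedit, U. Pinkall: Bonnet pairs and isothermic surfaces. {\em Duke Math. J.} 92 (1998).
\bibitem{krs} M. Kilian, W. Rossman, N. Schmitt: Delaunay ends of constant mean curvature surfaces. {\em Compos. Math.} 144 (2008).
\bibitem{kks} N. Korevaar, R. Kusner, B. Solomon: The structure of complete embedded surfaces with constant mean curvature. {\em J. Differential Geom.} 30 (1989).
\bibitem{ks} R. Kusner, N. Schmitt: The spinor representation of surfaces in space. arXiv:dg-ga/9610005.
\bibitem{mp} R. Mazzeo, F. Pacard: Constant mean curvature surfaces with Delaunay ends. {\em Comm. Anal. Geom.} 9 (2001).
\bibitem{my} W. Meeks, S.-T. Yau: The existence of embedded minimal surfaces and the problem of uniqueness. {\em Math. Z.} 179 (1982).
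\bibitem{skkr} N. Schmitt, M. Kilian, S.-P. Kobayashi, W. Rossman: Unitarization of monodromy representations and constant mean curvature trinoids in 3-dimensional space forms. {\em J. Lond. Math. Soc.} 75 (2007).
\bibitem{taimanov} I. Taimanov: The Weierstrass representation of closed surfaces in $\R^3$. {\em Funct. Anal. Appl.} 32 (1998).
\bibitem{traizet1} M. Traizet: Construction of constant mean curvature $n$-noids using the DPW method. {\em J. Reine Angew. Math.} 763 (2020).
\bibitem{traizet2} M. Traizet: Gluing Delaunay ends to minimal $n$-noids using the DPW method. arXiv:1710.09261.
\end{thebibliography}
\end{document}
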